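\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{The Crossover from Uniform to Minimal\\ Spanning Trees in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of $\Z^2$ independent uniform labels $U_e$, and weight each spanning tree by $\exp(-\beta\sum U_e)$. This model joins the uniform spanning tree ($\beta=0$) to the minimal one ($\beta=\infty$). We locate the transition between the two. On the scale $n$ it is governed by $\theta=\beta/(n^2\alpha_4(n))$, where $\alpha_4$ is the four-arm probability of critical percolation. For arbitrary $\beta=\beta(n)$ it is shown that: i) the rescaled trees are tight, and their limiting branches have dimension strictly between one and two; ii) conditionally on the labels, the tree has the same conformally invariant limit as the uniform tree if and only if $\theta\to0$; iii) the tree is asymptotic to the minimal spanning tree of the labels if and only if $\theta\to\infty$. The proofs rest on bounds for repeated crossings of annuli which are uniform in $\beta$. These come from choking circuits, supplied by near-critical percolation below the crossover length and by random walk above it.
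\end{abstract}

\tableofcontents

\section{Introduction}

The shape of a random spanning tree may be decided by entropy, as for the uniform spanning tree (UST), or by disorder, as for the minimal spanning tree (MST). Aizenman, Burchard, Newman and Wilson \cite{ABNW} showed that in the plane both can be controlled by one scheme. Boundary conditions decouple disjoint annuli, and in each annulus a circuit attached to the tree leaves little room for further crossings. They verified the required estimates separately, by random walk for UST and by percolation for MST.

Here we apply that scheme to a model in which entropy and disorder compete, and determine on which scales each of them prevails.

\subsection{Spanning trees in a random environment}

Let $(U_e)$ be independent and uniform on $[0,1]$, indexed by the edges of $\Z^2$. For $\beta\ge0$ define conductances
\begin{equation}
c_e=\exp\bigl(\beta(\tfrac12-U_e)\bigr).
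\end{equation}
On a finite subgraph, choose a spanning tree with probability proportional to the product of its conductances. The network is recurrent, so there is a unique infinite-volume limit. It is a single tree $\Gamma_\beta$, and Wilson's algorithm generates it \cite{Wilson,BLPS}. We write $\Gamma_\infty$ for the MST of the same labels. The model is self-dual: the dual edge has label $1-U_e$ and conductance $1/c_e$.

Makowiec, Salvi and Sun \cite{MSS} introduced this interpolation, under the name \emph{random spanning tree in random environment}. The basic problem is how fast $\beta$ must grow with the size of the system for the geometry to change from that of UST to that of MST. Work on it has centered on the complete graph \cite{MSS,Kusz}.

In the plane, the two ends of the family are well studied. UST has a conformally invariant scaling limit $\mu_{\rm UST}$, with SLE$_2$ branches \cite{Schramm,LSW}. MST has subsequential limits \cite{ABNW}, and a version on the triangular lattice has a unique limit \cite{GPS}. For fixed $\beta$ the branches still converge to SLE$_2$, by the invariance principle for random conductances \cite{SS} and a theorem of Yadin and Yehudayoff \cite{YY}.

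These results leave a wide gap when $\beta$ grows with the scale $n$. The network has ellipticity ratio $e^\beta$. The high-contrast homogenization estimates of \cite{AK} are quasi-polynomial in this ratio, and even polynomial ones would reach only $\beta$ of order $\log n$. In the other direction, a union bound on the gaps between labels identifies the tree in a box with MST once $\beta$ exceeds a large power of $n$.

The physics of strongly disordered resistor networks suggests where the change should occur. Transport is expected to become homogeneous at the correlation length of percolation with parameter $\frac12+\frac1\beta$ \cite{AHL,LeD,Wu}. We prove that this is the crossover length of the tree, with no loss beyond constant factors.

\subsection{Statement of the main results}

We use the spaces of \cite{ABNW}. Curves lie in the Riemann sphere and are compared in the uniform spherical distance, modulo reparametrization. Let $\Omega^{(2)}$ be the space of closed sets of curves, with the Hausdorff metric. For a tree $\Gamma$, let $\F_n(\Gamma)\in\Omega^{(2)}$ be the closure of the set of its finite paths, scaled by $1/n$.

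Throughout, $n\to\infty$ along an arbitrary sequence, and $\beta=\beta(n)$ is arbitrary.

\begin{thm}\label{thm:tight}
The laws of $\F_n(\Gamma_\beta)$, averaged over the labels, are tight. There are absolute constants $1<d_{\min}\le d_{\max}<2$ such that, almost surely under any limiting law:
\begin{itemize}
\item[i.] no curve with both endpoints in $\R^2$ passes through $\infty$;
\item[ii.] every non-constant curve has Hausdorff dimension in $[d_{\min},d_{\max}]$.
\end{itemize}
\end{thm}

Let $\alpha_4(n)$ be the probability, in critical bond percolation, of four alternating arms from an edge to distance $n$. Set
\begin{equation}
N(n)=n^2\alpha_4(n),\qquad \theta_n=\beta/N(n).
\end{equation}
The main result is the following.

\begin{thm}\label{thm:main}\
\begin{itemize}
\item[i.] \emph{(Weak disorder)} The conditional law of $\F_n(\Gamma_\beta)$ given the labels converges in probability to $\mu_{\rm UST}$ if and only if $\theta_n\to0$.
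\item[ii.] \emph{(Strong disorder)} The distance between $\F_n(\Gamma_\beta)$ and $\F_n(\Gamma_\infty)$ tends to zero in probability if and only if $\theta_n\to\infty$.
\end{itemize}
\end{thm}

\noindent{\bf Remarks.} 1) With the four-arm exponent $5/4$, computed for the triangular lattice in \cite{SW}, the transition is at $\beta=n^{3/4+o(1)}$. No exponent is used below.

2) Let $\mu$ be a limiting law for which $\theta_n$ tends to a positive finite number. Viewed from far away, $\mu$ converges to $\mu_{\rm UST}$. Under magnification, all its limit points are scaling limits of MST. Both statements follow from Theorem~\ref{thm:main} and \eqref{eq:N} by a diagonal argument. We do not prove that $\mu$ is determined by $\lim\theta_n$.

3) Part (ii) concerns macroscopic geometry. It does not assert that the two trees have the same edges.

\subsection{Outline of the paper}

Section~\ref{s:crit} recalls the criteria for regularity and roughness, and the facts we need about percolation. Section~\ref{s:choke} bounds repeated crossings in terms of choking circuits and gives two ways to produce them. The first needs paths of low resistance, which are constructed in Section~\ref{s:paths}. The second needs an invariance principle valid immediately above the crossover length, proved in Section~\ref{s:walk}. The criteria are verified in Section~\ref{s:verify}, and the theorems are proved in Section~\ref{s:concl}. The Appendix passes from random walk to its loop erasure.

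\section{Criteria and percolation estimates}\label{s:crit}

Distances are in lattice units and in the maximum norm, unless stated otherwise. We write $B(x,r)$ for a box and $D(x;r,R)$ for a square annulus, omitting $x$ when it is the origin. A \emph{circuit} in an annulus always surrounds the hole. The \emph{resistance} of a path is $\sum 1/c_e$. The \emph{conductance} of a dual path is the sum of $c_e$ over the edges it crosses.

\subsection{Regularity and roughness}

Consider the following conditions, with constants independent of $\beta$.
\begin{itemize}
\item[\bf (H1)] The probability that $k$ vertex-disjoint paths of the tree traverse $D(x;r,R)$ is at most $C_k(r/R)^{\lambda(k)}$ for $1\le r<R$. Here $\lambda(2)>0$ and $\lambda(k)\to\infty$.
\item[\bf (H2)] There is an aspect ratio with the following property. Fix $k$ rectangles of that shape, each at distance at least twice its diameter from the others. Then the upper limit of the probability that all are traversed lengthwise in $\F_n$ is at most $(3/4)^k$.
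\end{itemize}
By the theorems of Aizenman and Burchard \cite{AB}, in the form given in \cite[Sections 3 and 8.a]{ABNW}, these two conditions imply all the assertions of Theorem~\ref{thm:tight}. They hold for MST and for its dual \cite{ABNW}. In particular, for any $A$, the MST paths with endpoints in $B(An)$ stay in $B(A'n)$ with probability close to one, uniformly in $n$, if $A'$ is large.

\subsection{Near-critical percolation}

On the scale $n$ we use the labels
\[
t_e=N(n)(U_e-\tfrac12),\qquad\text{so that}\quad c_e=e^{-\theta_nt_e}.
\]
An edge is $t$-open if $t_e\le t$, and $t$-closed otherwise. Let $\alpha_4(m,n)$ be the critical four-arm probability in $D(m,n)$. Facts (P1) and (P2) below are standard \cite{Kesten,Nolin}. For (P3) see \cite[Section 1.3]{GPS} and \cite[Lemma 6.3]{DSV}.
\begin{itemize}
\item[\bf (P1)] For $m\le n$ one has $\alpha_4(m)\alpha_4(m,n)\le C\alpha_4(n)$. Also, for some $a>0$,
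\begin{equation}\label{eq:N}
(m/n)^2\le N(m)/N(n)\le C(m/n)^a .
\end{equation}
\item[\bf (P2)] For fixed $t$ and a fixed rectangle $R$, the probability of a $t$-open crossing of $nR$ is bounded below for large $n$. Let $\mathcal S(A,\eps,\Lambda)$ be the event that all $(-\Lambda)$-open paths and all $\Lambda$-closed dual paths meeting $B(An)$ have diameter less than $\eps n$. Then $\lim_{\Lambda\to\infty}\liminf_n\Pb(\mathcal S(A,\eps,\Lambda))=1$.
\item[\bf (P3)] Fix $\Lambda$. The probability that $D(m,n)$ has four alternating arms, with labels $t_e\le\Lambda$ on the primal arms and $t_e\ge-\Lambda$ on the dual arms, is at most $C(\Lambda)\alpha_4(m,n)$.
\end{itemize}

\section{Bracketing and choking circuits}\label{s:choke}

The labels are fixed in this section. The \emph{wired forest} of a finite vertex set is obtained by contracting its complement to a root, sampling the weighted spanning tree, and deleting the root.

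We use free-wired bracketing \cite{BLPS,ABNW} in this form. The restrictions of $\Gamma_\beta$ to disjoint, non-adjacent, connected regions jointly dominate independent wired forests of these regions. They are jointly dominated by independent free spanning trees.

For a forest in an annulus, let $K$ be the least number of its components met by a lattice circuit. Adding edges can only decrease $K$.

\begin{lem}\label{lem:K}
Let $K,K'$ be these numbers for the restrictions of a tree to two disjoint concentric annuli. If $k$ vertex-disjoint paths of the tree traverse both annuli, then $k\le K+K'-1$.
\end{lem}

\begin{proof}
Take an optimal circuit in each annulus. Each path has a segment joining the two circuits. Regard the segments as $k$ edges of a multigraph whose vertices are the $K+K'$ components. A cycle in this multigraph gives a closed walk in the tree. Each segment contains an edge which lies in neither annulus, and the closed walk would use such an edge exactly once. This is impossible, so the multigraph is a forest.
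\end{proof}

The first way to bound $K$ runs Wilson's algorithm along a prescribed path.

\begin{lem}\label{lem:chain}
Let $\gamma$ be a path or circuit in a wired region. Suppose it is separated from the root by a set of edges of total conductance $\mathcal C$. Let $X$ be the number of components of the wired forest meeting $\gamma$. Then
\[
\E X\le 1+\sum_{e\in\gamma}\min(1,\mathcal C/c_e),\qquad
\Pb(X=1)\ge\exp\Bigl(-\mathcal C\sum_{e\in\gamma}1/c_e\Bigr).
\]
\end{lem}

\begin{proof}
Start the walks at the vertices of $\gamma$, in order. Let $x$ follow $y$, and put $e=xy$. The walk from $x$ creates a new component only if it reaches the root before $y$. Give the excursions from $x$ their natural weights. Those reaching the root have weight at most $\mathcal C$, and those starting with $e$ have weight $c_e$. The conditional probability of a new component is therefore at most $\mathcal C/(\mathcal C+c_e)$. Both bounds follow.
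\end{proof}

The second way is the choking construction of \cite[Lemma 6.1]{ABNW}. Take a random walk which ends on the current tree. Cut it whenever it visits the growing tree, and use the pieces as the successive walks of Wilson's algorithm. We call this \emph{feeding} the walk to the algorithm.

\begin{lem}\label{lem:feed}
Consider a cycle removed in the chronological loop erasure of the whole walk. If it meets the initial tree, then all its vertices belong to the tree by the time it is closed.
\end{lem}

\begin{proof}
At every time, the loop erasure of the whole walk consists of vertices already in the tree, followed by the loop erasure of the unfinished piece. Indeed, a step to a vertex outside the tree changes the two erasures in the same way. A step into the tree adds the erased unfinished piece to the tree.

A cycle meeting the initial tree is not contained in the unfinished piece. It is therefore closed at a vertex of the tree, and at that moment its remaining vertices are added.
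\end{proof}

Such cycles are easy to force. Fix a polygonal curve in an annulus which winds around the hole and then crosses itself transversally. A walk which follows this curve closely must erase a circuit. Otherwise its loop erasure would lift to a path running the length of a thin tube in the universal cover, and the projection of such a path is not simple.

Consequently there is $p>0$, depending only on the aspect ratio, with the following property.
\begin{itemize}
\item[\bf (L)] If the walk from the middle of an annulus is close enough in law to Brownian motion, modulo time change, then it erases a circuit before leaving the annulus with probability at least $p$.
\end{itemize}

\section{Crossings of low resistance}\label{s:paths}

A near-critical crossing contains very many edges whose labels are close to $\frac12$. We need crossings which contain few of them. We select paths of minimal spanning trees and count their edges by four-arm events, a device used for critical first-passage percolation in \cite{DLW}.

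\subsection{Marked edges}

An edge $e$ has \emph{$s$-arms to distance $r$} if four alternating arms run from $e$ to distance $r$, with labels at most $s$ on the primal arms and at least $-s$ on the dual arms. This event does not depend on $t_e$.

Given $A,\eps$ and $\Lambda\ge1$, call $e\in B(An)$ \emph{marked} if it has $\max(|t_e|,\Lambda)$-arms to distance $\eps n$. The definition is self-dual. Put
\[
Z(\vartheta)=\sum_{e\text{ marked}}e^{-\vartheta|t_e|}.
\]

\begin{lem}\label{lem:marked}
There is an absolute constant $\kappa$ for which the following hold. The constants $C$ may depend on $A,\eps,\Lambda,\vartheta$, but not on $n$.
\begin{itemize}
\item[i.] $\E Z(\vartheta)\le C$ for every $\vartheta>0$.
\item[ii.] Let $d\le 2An$ and let $I$ be an interval. Count the pairs of edges $(e,f)$, at distance in $[d,2d)$, such that $e$ is marked, $|t_e|\le\Lambda$, $f$ has $\max(|t_f|,\Lambda)$-arms to distance $d/4$, and $t_f-t_e\in I$. The expected count is at most
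\[
C(d/n)^a\int_I(1+|s|)^\kappa\,ds .
\]
\end{itemize}
\end{lem}

\begin{proof}
For $s\ge1$ and $r\le An$,
\begin{equation}\label{eq:arms}
\Pb(e\text{ has $s$-arms to distance }r)\le Cs^\kappa\alpha_4(r).
\end{equation}
To see this, let $m\le r$ be maximal with $sN(m)\le N(n)$, or $m=1$ if there is no such value. By (P3) on the scale $m$, the probability is at most $C\alpha_4(m)$. By \eqref{eq:N}, $\alpha_4(m)\le C(r/m)^2\alpha_4(r)$ and $r/m\le Cs^{1/a}$.

Each $t_e$ has density at most $1/N(n)$, and there are $O(n^2)$ edges. Thus the labels of marked edges have intensity at most $C(1+|t|)^\kappa dt$. This gives (i).

For (ii), when $d$ is small compared with $\eps n$, use three independent events: the arms from $e$ to distance $d/4$, the arms around $e$ from $4d$ to $\eps n$, and the arms from $f$. Given $t_e,t_f$, their joint probability is at most
\[
C\alpha_4(d)\,\alpha_4(d,n)\,(1+|t_f|)^\kappa\alpha_4(d)
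\le C\alpha_4(n)\alpha_4(d)(1+|t_f|)^\kappa .
\]
For larger $d$ the last bound holds with the second event omitted. There are $O(n^2d^2)$ pairs, and the two labels have density at most $N(n)^{-2}$. The resulting factor is $N(d)/N(n)\le C(d/n)^a$.
\end{proof}

\subsection{Selection of crossings}

Fix a rectangle $R$ of width $w$. Its \emph{core} $R^\circ$ has the same axis and width $w/3$, and extends a further distance $w$ at both ends. Let $t(R)$ be the least level at which $nR^\circ$ has an open lengthwise crossing. Take $\eps\le w/10$, and take $A$ so large that the $w$-neighborhood of $R^\circ$ lies in $B(A)$.

\begin{lem}\label{lem:cross}
On $\mathcal S(A,\eps,\Lambda)$, for large $n$, there is a simple path $\gamma$ joining the ends of $nR^\circ$ such that:
\begin{itemize}
\item[i.] $\gamma$ contains a lengthwise crossing of $nR$;
\item[ii.] its labels are at most $t(R)$, and $t(R)\le\Lambda$;
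\item[iii.] its edges within distance $2\eps n$ of $nR$ are marked;
\item[iv.] its $(-\Lambda)$-open edges belong to $\Gamma_\infty$.
\end{itemize}
The dual statement, with the signs of the labels reversed, also holds.
\end{lem}

\begin{proof}
No $\Lambda$-closed dual path crosses the core, so $t(R)\le\Lambda$. Let $x,y$ be the endpoints of a $t(R)$-open crossing of the core. Add $2\Lambda$ to the label of every $(-\Lambda)$-closed edge outside the core. Let $\gamma$ be the path from $x$ to $y$ in the minimal spanning tree of $B(An)$ for the modified labels.

This path minimizes the largest modified label. So it uses no modified edge, and (ii) holds. Its excursions out of the core are $(-\Lambda)$-open and hence small, which gives (i). On each $(-\Lambda)$-open cluster which it meets, both trees restrict to the minimal spanning tree of that cluster. This gives (iv).

Finally, let $e\in\gamma$ be as in (iii). Removing $e$ splits the tree into two parts. The edges between these parts form a dual curve which separates $x$ from $y$ and crosses $\gamma$ only at $e$. Its other edges have modified labels above $t_e$, hence true labels at least $\min(t_e,-\Lambda)$. Since $e$ is far from $x$, from $y$ and from the boundary of the box, this curve and $\gamma$ provide the four arms.
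\end{proof}

We call these crossings \emph{selected}. A selected circuit is one contained in the selected crossings of four thin rectangles forming a frame.

\section{Random walk above the crossover length}\label{s:walk}

\begin{prop}\label{prop:ip}
Suppose $\theta_n\to0$, and fix $A$. Run the walk with conductances $(c_e)$ from $x$ until it leaves $B(2An)$, and scale it by $1/n$. Compare its conditional law, as a curve, with that of Brownian motion from $x/n$ stopped on leaving $B(2A)$. The Prokhorov distance tends to zero in probability, uniformly in $x\in B(An)$.
\end{prop}

The proof has three steps: energy estimates, concentration of exit distributions, and symmetry. Write $\En(f,g)=\sum_ec_e\nabla f(e)\nabla g(e)$ and $\En(f)=\En(f,f)$. Let $\En(f;V)$ be the part of the latter sum inside $V$.

\subsection{Energy estimates}

Let $b$ be the least integer $b\ge n_0$ with $N(b)\ge\beta$, where $n_0$ is a large constant. This is the crossover length. By \eqref{eq:N}, $b/n\to0$. Put $\sigma=\sqrt{b/n}$ and $s_0=\sigma n$.

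Call the environment \emph{regular} if the following hold for all $x\in B(A'n)$ and $s_0\le s\le A'n$, where $A'$ is a fixed large multiple of $A$.
\begin{itemize}
\item[\bf (R1)] For every function $f$ there is a circuit in $D(x;s,2s)$ on which $(\osc f)^2\le C_0\,\En(f;D(x;s,2s))$.
\item[\bf (R2)] There is a function $0\le\chi\le1$, equal to $1$ on $B(x,s)$ and to $0$ off $B(x,2s-1)$, with $\En(\chi)\le C_0$.
\end{itemize}

\begin{lem}\label{lem:regular}
For a suitable absolute constant $C_0$, the environment is regular with probability at least $1-Ce^{-c/\sigma}$.
\end{lem}

\begin{proof}
Fix a small $\eta>0$. There are $n_0$ and $M$ such that, with probability at least $1-\eta$, a $3b\times b$ rectangle has a lengthwise crossing of resistance at most $M$ and a lengthwise dual crossing of conductance at most $M$. If $b=n_0$, this holds because $\beta$ is bounded. Otherwise $\frac14\le\theta_b\le1$. A selected crossing on the scale $b$ then has resistance at most $e^{2\Lambda}Z(\frac14)$, and (P2) and Lemma~\ref{lem:marked} apply.

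Center such a rectangle on each edge of $2b\Z^2$. Call a site of this coarse lattice good if its four rectangles have both crossings. Good sites have finite-range dependence. For small $\eta$ they dominate a highly supercritical independent percolation \cite{LSS}. Hence, with $m=s/b$, the middle part of $D(x;s,2s)$ contains $cm$ disjoint circuits of good sites, except with probability $Ce^{-cm}$ \cite[Section 11.3]{Grimmett}. Since $m\ge1/\sigma$, we may take a union bound over coarse centers and radii.

We obtain $cm$ lattice circuits. They use each edge a bounded number of times and have total resistance $O(m^2)$. By Cauchy--Schwarz, the oscillations of $f$ on them sum to at most $Cm\,\En(f;D(x;s,2s))^{1/2}$. This proves (R1).

We likewise obtain $cm$ dual circuits. Let $\chi$ be the average of the indicators of their interiors. Its gradient is $O(1/m)$ and is supported on edges of total conductance $O(m^2)$. This proves (R2).
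\end{proof}

We draw three consequences for a regular environment. All use the identity
\begin{equation}\label{eq:ground}
\En(\psi f)=\sum_{e=xy}c_ef(x)f(y)(\nabla\psi(e))^2,
\end{equation}
valid for finitely supported $\psi$ if $f$ is harmonic wherever $\psi f\ne0$.

\smallskip\noindent\emph{Interior regularity.}
Let $f>0$ be harmonic in $B(x,4s)$, and let $\chi$ be the cutoff for $D(x;2s,4s)$. Taking $\psi=\chi/f$ in \eqref{eq:ground} gives $\En(\log f;B(x,2s))\le C_0$. By (R1) and the maximum principle, $\max f\le C\min f$ on $B(x,s)$. Iterating this Harnack inequality, we find $a'>0$ such that every harmonic function satisfies
\begin{equation}\label{eq:holder}
\osc_{B(x,s)}f\le C(s/s')^{a'}\osc_{B(x,s')}f,\qquad s_0\le s\le s'.
\end{equation}

\smallskip\noindent\emph{Boundary regularity.}
Let $Q$ be a box, and let $x\in Q$ be within distance $s\ge s_0$ of $Q^c$. Then, for $\ell\ge 2s$,
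\begin{equation}\label{eq:bdry}
\Pb_x\bigl(\text{the walk leaves $B(x,\ell)$ before it leaves $Q$}\bigr)\le C\log(\ell/s)^{-1/2}.
\end{equation}
Indeed, regard this probability as a function $f$ of the starting point, equal to zero off $Q$. By \eqref{eq:ground} with $\psi=\chi$, its energy in $B(x,\ell/2)$ is at most $C_0$. Some dyadic annulus between $s$ and $\ell/2$ therefore carries energy $O(1/\log(\ell/s))$. The circuit given there by (R1) meets $Q^c$, and the maximum principle gives \eqref{eq:bdry}.

\smallskip\noindent\emph{The Green function.}
Let $Q$ be a box of size comparable to $n$, and let $G$ be its Green function with a pole $z$ near the center. Thus $\En(G,f)=f(z)$ for $f$ vanishing off $Q$. Then
\begin{equation}\label{eq:green}
\En\bigl(G;B(z,30s_0)^c\bigr)\le C\log(1/\sigma).
\end{equation}
To prove this, let $g$ be the maximum of $G$ off $B(z,30s_0)$, attained at $x$. The left side is at most $\En(G\wedge g)\le g$.

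Choose a chain of $O(\log(1/\sigma))$ annuli, with geometrically growing radii and bounded overlap, leading from $D(x;s_0,2s_0)$ to $Q^c$. Place them so that circuits in consecutive annuli must intersect. Apply (R1) to $G\wedge g$ in each of them. This function attains $g$ on the first circuit, by the maximum principle, and attains $0$ on the last. Cauchy--Schwarz gives $g^2\le Cg\log(1/\sigma)$, as required.

\subsection{Concentration of exit distributions}

The next lemma uses the resampling method of quantitative homogenization (compare \cite{GO}). We resample whole blocks, so that no bound on individual conductances is needed.

\begin{lem}\label{lem:var}
Fix $h>0$ and a bounded Lipschitz function $\varphi$. Let $u$ be harmonic in $Q=B(z,hn)$, with boundary values $\varphi((\cdot-z)/n)$. Then ${\rm Var}\,u(z)\to0$.
\end{lem}

\begin{proof}
Divide the edges into groups. One group is the layer of width $\sqrt\sigma\,n$ along the boundary of $Q$. The others are blocks of side $s_0$. By the Efron--Stein inequality, it suffices to sum the mean squared changes of $u(z)$ caused by resampling one group. By Lemma~\ref{lem:regular}, we may assume that the environment is regular both before and after resampling. Primes will refer to the resampled environment.

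For the layer, couple the two walks until they reach it. By \eqref{eq:bdry}, both then exit within distance $\sigma^{1/4}n$ with probability $1-o(1)$. So this contribution is $o(1)$.

Now take a block with center $w$, at distance at least $40s_0$ from $z$. Let $\chi$ and $\chi_1$ be the cutoffs for $D(w;4s_0,8s_0)$ and $D(w;s_0,2s_0)$. Flatten $u'$ and $G$ near the block:
\[
\tilde u=u'-\chi\,(u'-u'(w)),\qquad \tilde G=G-\chi_1(G-G(w)).
\]
Since $\chi(z)=0$ and $\tilde u$ is constant on $B(w,4s_0)$,
\[
u'(z)-u(z)=\En(u',G)=\En(\tilde u,G)=\En'(\tilde u,\tilde G)=-\En'\bigl(\chi(u'-u'(w)),\tilde G\bigr).
\]
By \eqref{eq:ground} and \eqref{eq:holder}, $\En'(\chi(u'-u'(w)))\le C\sigma^{a'}$.

The function $\tilde G$ is constant on the block, so its two energies agree. By (R1) and the maximum principle, $(\osc_{B(w,2s_0)}G)^2\le C\En(G;B(w,4s_0))$. Together with (R2), this gives $\En'(\tilde G;B(w,8s_0))\le C\En(G;B(w,8s_0))$. Hence
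\begin{equation}\label{eq:infl}
|u'(z)-u(z)|^2\le C\sigma^{a'}\En(G;B(w,8s_0)).
\end{equation}
By \eqref{eq:green}, the sum over these blocks is $O(\sigma^{a'}\log(1/\sigma))$.

A bounded number of blocks near $z$ remain. For these, apply \eqref{eq:infl} with a pole at distance $100s_0$ from $z$, and return to $z$ by \eqref{eq:holder}. Each contributes $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ip}]
Let $\nu_n$ be the exit distribution from $B(hn)$ of the walk started at the origin, averaged over the labels and scaled by $1/n$. It is invariant under quarter turns, so it has mean zero and scalar covariance. It is carried by points at distance comparable to $h$ from the origin. By Donsker's theorem, for small $h$ a random walk with steps $\nu_n$ is close to Brownian motion modulo time change, uniformly for large $n$.

Fix such an $h$, and a finite net of spacing $h'n$, where $h'\ll h$. From its current position, run our walk until it leaves $B(z,hn)$, where $z$ is the nearest point of the net. By \eqref{eq:holder}, the exit distribution is within $C(h'/h)^{a'}$ in total variation of the one from $z$. By Lemma~\ref{lem:var}, the latter is weakly close to the translate of $\nu_n$, for all net points at once, with probability tending to one.

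Thus any fixed number of successive exit positions is approximated by the walk with steps $\nu_n$. Between two exits the rescaled walk moves by $O(h)$. Let $n\to\infty$, then $h'\to0$, and then $h\to0$.
\end{proof}

\section{Verification of H1 and H2}\label{s:verify}

Let $K_n$ be the number $K$ for the wired forest in $D(n,4n)$. Probabilities now include the average over the labels.

\begin{lem}\label{lem:Ktight}
The variables $K_n$ are tight, uniformly in $n$ and $\beta$. Moreover, $\Pb(K_n=1)\ge c>0$ for all $\beta$ and all $n$ above an absolute constant.
\end{lem}

\begin{proof}
Fix $\eta>0$. Bounded values of $n$ do not affect tightness. Divide the annulus into an inner and an outer half. By Proposition~\ref{prop:ip}, there is $\theta_0>0$ such that, for large $n$ and $\theta_n\le\theta_0$, property (L) applies in both halves with probability at least $1-\eta$.

\smallskip\noindent\emph{The case $\theta_n\le\theta_0$.}
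Start Wilson's algorithm on the border between the two halves. The first branch traverses one of them. Then feed independent walks to the algorithm, each started in the middle of that half and run to the root. Each creates at most one new component, and only at its last step.

With probability at least $p$, a given walk erases a circuit in that half. This circuit meets the first branch, so by Lemma~\ref{lem:feed} it is absorbed by the existing components. Hence $\Pb(K_n>k)\le\eta+(1-p)^k$ and $\Pb(K_n=1)\ge(1-\eta)p$.

\smallskip\noindent\emph{The case $\theta_n\ge\theta_0$.}
Choose $\Lambda$ so that the event $\mathcal S$ has probability at least $1-\eta$. Take a selected circuit $\gamma$ in $D(2n,3n)$, and selected dual circuits in $D(n,2n)$ and $D(3n,4n)$. The edges $f$ crossed by the dual circuits separate $\gamma$ from the root, and satisfy $t_f\ge-\Lambda$. With $Z=Z(\theta_0)$, Lemma~\ref{lem:chain} gives
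\begin{align*}
\E(K_n-1\mid U)&\le\#\{e\in\gamma:t_e>-\Lambda\}+\sum_{e\in\gamma,\ t_e\le-\Lambda}\ \sum_fe^{-\theta_n(t_f-t_e)}\\
&\le e^{\theta_0\Lambda}Z+e^{2\theta_0\Lambda}Z^2 .
\end{align*}
The right side is tight by Lemma~\ref{lem:marked}. This completes the proof of tightness.

For the lower bound, fix $\theta_0$ corresponding to $\eta=\frac12$. Choose the frames so that the primal cores are disjoint from the dual ones. By (P2) and Harris' inequality, with probability at least some $c_1>0$ the primal cores have $0$-open crossings and the dual cores have $0$-closed dual crossings. Choose $\Lambda$, and then $M$, so that $\mathcal S\cap\{Z\le M\}$ has probability at least $1-c_1/2$. On the intersection of these events $t_e\le0\le t_f$ throughout. Lemma~\ref{lem:chain} then gives $\Pb(K_n=1\mid U)\ge e^{-M^2}$.
\end{proof}

\begin{prop}\label{prop:H}
The trees $\Gamma_\beta$ satisfy {\bf H1} and {\bf H2}, uniformly in $\beta$.
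\end{prop}

\begin{proof}
The annulus $D(x;r,R)$ contains at least $c\log(R/r)-C$ pairs of mutually separated annuli of aspect ratio $4$. By Lemma~\ref{lem:K}, $k$ disjoint traversals force $K+K'\ge k+1$ in every pair. This event is decreasing. We may therefore pass to wired forests, which remain independent after averaging over the labels.

By Lemma~\ref{lem:Ktight}, the probability for one pair is at most some $q_k$, where $q_2<1$ and $q_k\to0$. This is {\bf H1}, with $\lambda(k)=c\log(1/q_k)$.

For {\bf H2} we follow \cite[Section 7]{ABNW}. Enclose the rectangles in disjoint discs, each centered at a lattice point next to the middle of a long side. Free boundary conditions on the discs make traversals more likely and independent. In one disc, the four quarter turns of the rectangle cannot all be traversed, since this would create a cycle. By the symmetry of the averaged law, each is traversed with probability at most $3/4$.
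\end{proof}

\section{Conclusion}\label{s:concl}

Theorem~\ref{thm:tight} follows from Proposition~\ref{prop:H} and the criteria of Section~\ref{s:crit}. We now prove the four implications of Theorem~\ref{thm:main}.

\subsection{Weak disorder}

Suppose $\theta_n\to0$. After passing to a subsequence, we may fix labels for which regularity and the conclusion of Proposition~\ref{prop:ip} hold for every $A$. Let $T$ be the subtree of $\Gamma_\beta$ spanned by a net of spacing $sn$ in $B(2An)$.

\smallskip\noindent\emph{The subtree $T$ has the same limit as for $\beta=0$.}
Generate the wired forest of $B(A'n)$ by Wilson's algorithm, starting with the net points. Apply Proposition~\ref{prop:lerw} successively. The branches converge jointly, as curves, to simple arcs whose law does not depend on $\beta(n)$. Each arc meets the earlier ones at most at its endpoint, so the paths formed from these branches converge as well.

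For large $A'$, all the net points lie in one component with probability close to one. This is because each later walk closes a loop around the first net point before leaving the box. By bracketing, the wired forest can be coupled as a subgraph of $\Gamma_\beta$. When the net lies in one component, the two forests then give the same subtree $T$.

\smallskip\noindent\emph{The rest of the tree consists of small pieces.}
Fix $\eps>0$ and $x\in B(An)$, and condition on $T$. Feed $k$ independent walks to Wilson's algorithm with initial tree $T$. Each starts in the middle of $D(x;\eps n,2\eps n)$, runs until it leaves this annulus, and then continues until it hits $T$.

By (L), one of them erases a circuit of the annulus, except with probability $(1-p)^k$. For small $s$, all $k$ walks stay in $B(x,3\eps n)$ with probability close to one. Indeed, a Brownian path quickly surrounds a nearby net point, and any such loop meets $T$.

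The erased circuit also meets $T$. By Lemma~\ref{lem:feed}, each of its vertices is joined to $T$ within $B(x,3\eps n)$. The same is then true of every vertex of $B(x,\eps n)$.

Cover $B(An)$ by a bounded number of such boxes, and choose first $k$ and then $s$. With probability close to one, every path of $\Gamma_\beta$ is, after scaling, within spherical distance $C(\eps+1/A)$ of a path of $T$. All of this applies equally to $\beta=0$. Hence the conditional law converges to $\mu_{\rm UST}$. \qed

\subsection{Strong disorder}

Suppose $\theta_n\to\infty$. Below, ``with high probability'' means that the failure probability can be made arbitrarily small, for large $n$, by the indicated choice of constants.

The tree $\Gamma_\infty$ has one end, so removing an edge $e$ leaves a finite part. The edges leaving this part form the \emph{cut} of $e$. Its dual is a cycle, and all its edges other than $e$ have labels above $t_e$.

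\smallskip\noindent\emph{Choice of constants.}
Fix $\eps$, and put $A=1/\eps$. Choose $A_1$ and $A_2$ so that, with high probability, the MST paths between points of $B(2An)$ stay in $B(A_1n)$, and the cuts of their edges stay in $B(A_2n)$.

Cover $B(2A_1n)$ by horizontal and by vertical strips of width $10\eps n$. Choose $\Lambda$ so that $\mathcal S(3A_2,\eps,\Lambda)$ holds with high probability. In each strip take a selected crossing and a selected dual crossing. They form the \emph{primal grid} and the \emph{dual grid}, whose cells have diameter $O(\eps n)$.

Apply Lemma~\ref{lem:marked}(ii), with $\Lambda+1$ in place of $\Lambda$, and sum over dyadic $d$. We obtain $\eps'<\eps$ such that, with high probability,
\begin{equation}\label{eq:sep}
\text{distinct marked edges with $|t_e|\le\Lambda+1$ are at least $12\eps'n$ apart.}
\end{equation}

Let the \emph{trunk} consist of the edges of $\Gamma_\infty$ whose finite part has diameter at least $4\eps'n$. It is connected, and every MST path of diameter $10\eps'n$ meets it.

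Choose $\Lambda'\ge\Lambda+1$ so that $\mathcal S(3A_2,\eps'/2,\Lambda')$ holds with high probability. Then MST edges in this box whose cuts have diameter at least $\eps'n/2$ have labels at most $\Lambda'$. From a trunk edge $e$, one can follow such edges to distance $\eps'n$ in both directions. The cut of $e$ supplies two dual arms. So every trunk edge in $B(A_1n)$ has $t_e\le\Lambda'$ and is marked for the parameters $(3A_2,\eps',\Lambda')$.

From now on we use this larger set of marked edges. Call a marked edge \emph{low} if $t_e<-\Lambda-1$, and \emph{high} if $t_e\ge-\Lambda$.

\smallskip\noindent\emph{Step 1: trunk edges which are not low belong to $\Gamma_\beta$.}
Let $e$ be such an edge, on an MST path between points of $B(2An)$. By Kirchhoff's formula, $e\in\Gamma_\beta$ with conditional probability $c_eR_{\rm eff}(e)$. This is at least $c_e$ divided by the total conductance of the cut. Hence
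\[
\Pb(e\notin\Gamma_\beta\mid U)\le\sum_{f\in{\rm cut}(e),\ f\ne e}e^{-\theta_n(t_f-t_e)} .
\]
For each such $f$, the MST path between its endpoints passes through $e$ and has labels below $t_f$. Together with the cut, it gives $f$ four arms reaching the vicinity of $e$. Thus $(e,f)$ is counted in Lemma~\ref{lem:marked}(ii). On the events above, the sum over all $e$ has expectation at most
\[
C\int_0^\infty e^{-\theta_ns}(1+s)^\kappa\,ds\longrightarrow0 .
\]

\smallskip\noindent\emph{Step 2: low edges are replaced by short detours.}
The \emph{detour} of $e=xy$ is the path from $x$ to $y$ in $\Gamma_\beta$. It is the loop erasure of the walk from $x$ to $y$. That walk traverses a given edge $f$ at most $2c_fR_{\rm eff}(e)\le2c_f/c_e$ times on average.

For $\theta_n\ge1$, the conditional probability that the detour of some low edge uses some high edge is therefore at most
\[
2\sum_{e\text{ low}}\ \sum_{f\text{ high}}e^{-\theta_n(t_f-t_e)}\le 2e^{1-\theta_n}e^{2\Lambda}Z(1)^2 .
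\]
This tends to zero in probability. All edges crossed by the dual grid are high. So the detours of low edges in $B(A_1n)$ have diameter $O(\eps n)$.

\smallskip\noindent\emph{Step 3: comparison along the trunk.}
Let $x,y\in B(2An)$ lie on the trunk. In the MST path from $x$ to $y$, replace each low edge by its detour. By Steps 1 and 2, we get a walk in $\Gamma_\beta$ which traverses each high edge of the path exactly once.

The $\Gamma_\beta$-path from $x$ to $y$ is the loop erasure of this walk. Since $\Gamma_\beta$ is a tree, that path traverses the same high edges in the same order. Between two consecutive high edges the MST path is $(-\Lambda)$-open, so there both paths have diameter $O(\eps n)$. Thus the two paths are within $O(\eps n)$ of each other as curves.

\smallskip\noindent\emph{Step 4: every vertex is attached to the trunk nearby.}
For $\Gamma_\infty$ this holds by the definition of the trunk. For $\Gamma_\beta$, start at a vertex of $B(An)$ and follow any long path of that tree. Within distance $O(\eps n)$ it meets the primal grid, at a vertex $v$.

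Let $\gamma$ be the path from Lemma~\ref{lem:cross} which contains $v$. Let $P$ be its maximal subpath through $v$ with labels below $-\Lambda-1$. Then $P$ is an MST path of diameter less than $\eps n$, and its edges are low. It is bounded at its two ends by distinct edges to which \eqref{eq:sep} applies. So $P$ has diameter at least $10\eps'n$, and it meets the trunk. By Step 2, $\Gamma_\beta$ joins $v$ to a trunk vertex within distance $O(\eps n)$.

\smallskip
After scaling, the complement of $B(An)$ has spherical diameter $O(\eps)$. By Step 4, every path of either tree is therefore within $O(\eps)$ of a path of the same tree between trunk vertices in $B(2An)$. Step 3 now gives $\dist(\F_n(\Gamma_\beta),\F_n(\Gamma_\infty))\le C\eps$ with high probability. \qed

\subsection{Sharpness}

Let $R=[-5,5]\times[1,2]$. Let $H$ be the event that the tree contains a path in $nR$ from $\{x_1\le-4n\}$ to $\{x_1\ge4n\}$. A tree cannot satisfy $H$ together with its three rotations by quarter turns. This remains true if the events are relaxed by a small distance. In particular, the relaxed event has probability at most $3/4$ for UST.

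By bracketing and Lemma~\ref{lem:chain},
\begin{equation}\label{eq:H}
\Pb(H\mid U)\ge e^{-\rho\,\mathcal C}
\end{equation}
whenever $nR$ contains a lattice path between these two sets with resistance $\rho$, surrounded by a dual circuit in $nR$ with conductance $\mathcal C$.

\smallskip\noindent\emph{Necessity in (i).}
Suppose $\theta_n\ge\theta_0>0$ along a subsequence. Put $m=\lceil\zeta n\rceil$, with $\zeta$ small and fixed. By \eqref{eq:N}, $\theta_m\ge c\theta_0\zeta^{-a}$.

Work on the scale $m$. By (P2) and Lemmas~\ref{lem:marked} and~\ref{lem:cross}, there are absolute constants $c_2,M$ with the following property. With probability at least $c_2$, a $3m\times m$ rectangle has a selected crossing with labels at most $-1$, and $Z(1)\le M$. Such a crossing has resistance at most $Me^{1-\theta_m}$.

The existence of a crossing with this bound on its resistance is a decreasing event in the labels of the rectangle. By Harris' inequality, we can join $O(1/\zeta)$ such crossings along the axis of $nR$, with probability at least $c(\zeta)>0$. Independently, we can do the same for a dual circuit near the boundary of $nR$. Then $\rho$ and $\mathcal C$ are both $O(\zeta^{-1}e^{-\theta_m})$, which tends to zero with $\zeta$.

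By \eqref{eq:H}, $\Pb(H\mid U)\ge0.9$ on an event whose probability is bounded below. This excludes convergence of the conditional law to $\mu_{\rm UST}$ in probability.

\smallskip\noindent\emph{Necessity in (ii).}
Suppose $\theta_n$ is bounded along a subsequence. If $\theta_n\to0$ along a further subsequence, the conditional law tends to $\mu_{\rm UST}$, which is not a point mass. The tree then cannot be asymptotic to any function of the labels.

Otherwise $\theta_n$ stays in a compact subset of $(0,\infty)$. For a selected crossing and a selected dual circuit, $\rho$ and $\mathcal C$ are then tight by Lemma~\ref{lem:marked}. So, with probability at least $\frac12$, each of the four rotations of $H$ has conditional probability at least some $c>0$.

If the distance between the two trees tended to zero in probability, $\Gamma_\infty$ would satisfy all four relaxed events with probability at least $\frac12-o(1)$. This is impossible, and Theorem~\ref{thm:main} is proved. \qed

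\appendix
\section{Convergence of the loop-erased walk}

Yadin and Yehudayoff \cite{YY} deduce convergence to SLE$_2$ from an invariance principle for rescalings of one planar graph. Our networks and our domains both vary with $n$, so we include the argument. It follows \cite{LSW,YY}, and its last step adapts an idea of \cite{Schramm}. All lengths are now scaled by $1/n$.

\begin{prop}\label{prop:lerw}
Take deterministic conductances for which regularity and the conclusion of Proposition~\ref{prop:ip} hold for every $A$. Let $S_n$ be a connected set formed by the boundary of a fixed box and a fixed number of lattice paths inside it, which converge as curves. Let $S$ be the limit, let $z\notin S$ lie in the box, and let $D$ be the component of $z$ in the complement of $S$.

Then the loop erasure of the walk from $z$ to $S_n$ converges in law, as a curve. The limit is the time reversal of radial {\rm SLE}$_2$ in $D$, aimed at $z$ and started according to harmonic measure.
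\end{prop}

\begin{proof}
Let $D_n$ be any simply connected lattice domains in the box, with inradius at $z$ bounded below. Let $\psi_n$ map $D_n$ conformally onto the unit disc, with $\psi_n(z)=0$.

\smallskip\noindent\emph{1. The image of the walk.}
We use two standard consequences of the length--area principle, both uniform over these domains. Connected sets of small diameter have images of small diameter. Also, a path whose image starts very close to the unit circle and travels a fixed distance must meet a short crosscut of $D_n$.

On meeting such a crosscut the walk is near $\partial D_n$. It then closes a small loop which hits $\partial D_n$, with probability close to one. So the image of the walk is absorbed near the point at which it first approaches the circle. Away from the circle, the invariance principle applies. Thus the image converges, modulo time change, to Brownian motion stopped on the circle.

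\smallskip\noindent\emph{2. The Poisson kernel.}
Let $u_n$ be the tip of a slit in $\partial D_n$, and normalize $\psi_n(u_n)=1$. Let $f_n(v)$ be the probability that the walk from $v$ exits at $u_n$, divided by the same probability from $z$. By the Harnack inequality, \eqref{eq:holder} and Step 1, $f_n\circ\psi_n^{-1}$ has locally uniform subsequential limits. They are positive and harmonic, with value $1$ at the origin.

Suppose $\psi_n(v)$ is close to the circle and at distance at least $s$ from $1$. By the maximum principle, there is a path from $v$ to $u_n$ on which $f_n\ge f_n(v)$.

Consider two thin tubes in the disc. Both lead from $0$ along the real axis to the circle $|\zeta-1|=s/2$, and then follow it to the boundary, one in each direction. Two trajectories which follow these two tubes together separate $v$ from $u_n$. So, for one of the tubes, every trajectory following it meets the path. By Step 1 each tube is followed with probability at least $c(s)>0$. Optional stopping gives $f_n(v)\le1/c(s)$.

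By Step 1 again, every limit vanishes continuously on the circle away from $1$. It is therefore the Poisson kernel $(1-|\zeta|^2)/|1-\zeta|^2$. Since the domains were arbitrary, the convergence is uniform over them.

\smallskip\noindent\emph{3. The driving function.}
Explore the loop erasure backwards from $S_n$. The probability of a given terminal segment is a product of two factors. One is the probability that the walk first hits the union of $S_n$ and this segment at its tip. The other does not depend on the starting point. Hence $f_n(v)$, computed in the slit domain, is a likelihood ratio. It is a martingale as long as $v$ stays well inside the component of $z$.

The martingale property and Step 2 are the two inputs of the identification in \cite[Remark 3.6 and Theorem 3.7]{LSW}. Expanding the Poisson kernel at the origin, that argument shows that the increments of the radial driving function converge to those of $\sqrt2$ times a Brownian motion. The starting point is asymptotically uniform on the circle, by Step 1.

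We may therefore couple the curves so that, on bounded intervals of capacity time, the slit domains converge in the Carath\'eodory sense to those of SLE$_2$. The trace of SLE$_2$ is a simple arc.

The two ends of the discrete curve cause no difficulty. The walk stops soon after it approaches $S_n$, and it is unlikely to return very close to $z$ after moving a fixed distance away. So the whole loop erasure lies in a shrinking neighborhood of the arc, and joins its ends.

\smallskip\noindent\emph{4. Absence of backtracking.}
Let $O,O'$ be finite unions of rational discs, with $z\in O$ and $\overline O\subset O'$. Let $v$ be the first vertex of the loop erasure outside $O$. We claim that, after leaving $O'$, the loop erasure comes within distance $s$ of $v$ with probability tending to zero as $n\to\infty$ and then $s\to0$.

The number of passages of the walk from $O$ to the complement of $O'$ is tight. At the end of one of these passages, $v$ is already the first vertex outside $O$ of the current loop erasure, and the part of the final path in question has yet to be traced. At the end of each passage, the current candidate for $v$ is known. The walk is unlikely to approach that given point again. This proves the claim.

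Suppose the curves advanced along the arc to a point $q$ and then returned to an earlier point $p$. Choose $O$ and $O'$ to be thin neighborhoods of the arc from $z$ to a point strictly between $p$ and $q$. The return would pass within $o(1)$ of $v$, contrary to the claim. There are only countably many pairs $O,O'$. Hence the curves follow the arc monotonically in the limit, and they converge as curves.
\end{proof}

\end{document}
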